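# Nash-Williams' matroid intersection conjecture in every cardinality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Nash-Williams' intersection conjecture for finitary matroids on ground sets of arbitrary cardinality. More generally, we prove the intersection conjecture and the Bowler–Carmesin packing/covering conjecture for all direct sums of a finitary and a cofinitary matroid. The countable cases are due to Joó. We also obtain a weighted intersection theorem for finitary matroids. All results are theorems of ZFC.

## 1. Introduction

Matroids may be infinite, in the sense of [BDKPW]. A matroid is *finitary* if all its circuits are finite, and *cofinitary* if its dual is finitary. We call it *mixed* if it is the direct sum of a finitary and a cofinitary matroid. We write $M.X$ for the contraction of $M$ onto $X$.

Matroids $M,N$ on a set $\Omega$ have the *intersection property* if there are a common independent set $I$ and a partition $\Omega=\Omega_M\sqcup\Omega_N$ such that $I\cap\Omega_M$ spans $\Omega_M$ in $M$ and $I\cap\Omega_N$ spans $\Omega_N$ in $N$. For finite $\Omega$ this always holds, by Edmonds' intersection theorem. Nash-Williams conjectured that it holds for any two finitary matroids (see [AZ]).

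**Theorem 1.** Any two mixed matroids on the same ground set have the intersection property. In particular, Nash-Williams' conjecture is true.

**Theorem 2.** For every family $(M_i:i\in\Theta)$ of mixed matroids on $\Omega$ there is a partition $\Omega=\Omega_p\sqcup\Omega_c$ such that the matroids $M_i|\Omega_p$ have pairwise disjoint spanning sets, and the matroids $M_i.\Omega_c$ have independent sets whose union is $\Omega_c$.

Theorem 2 is the packing/covering conjecture of [BC] for mixed matroids. The next result is an infinite form of Frank's weight-splitting theorem [F]. Its case $w\equiv1$ is Nash-Williams' conjecture.

**Theorem 3.** Let $M,N$ be finitary matroids on $\Omega$ and let $w:\Omega\to\mathbb Z_{\ge0}$ be bounded. There are a common independent set $I$ and bounded functions $u,v:\Omega\to\mathbb Z_{\ge0}$ such that:

1. $u+v\ge w$, with equality on $I$;
2. for every $t\ge1$, the set $I\cap\{u\ge t\}$ spans $\{u\ge t\}$ in $M$, and $I\cap\{v\ge t\}$ spans $\{v\ge t\}$ in $N$.

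Consequently $w(J\setminus I)\le w(I\setminus J)$ for every common independent set $J$.

### Previous results

Aharoni's infinite König theorem [A], which builds on [ANS], is the case of two partition matroids. Aharoni and Ziv [AZ] treated countable finitary matroids when one is a direct sum of matroids of finite rank. Aigner-Horev, Carmesin and Fröhlich [ACF] treated one nearly finitary and one nearly cofinitary matroid. They also showed that Nash-Williams' conjecture implies the infinite Menger theorem for graphs [AB].

Joó proved the conjecture for countable ground sets [J1], and then proved the following extension. It is the only intersection theorem that we use.

**Theorem J** (Joó [J2]). Any two mixed matroids on the same countable ground set have the intersection property.

Towards the uncountable finitary case, Joó [J3] showed that a common independent set $I$ with $r(M/I)<r(N/I)$ yields an obstruction called a hindrance.

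Two preprints have announced proofs of the conjecture: [P1] for finitary matroids and [P2] for all matroids. I have not had access to their arguments and know of no confirmation of either claim. Nothing here depends on them. Their claims overlap with Theorems 1 and 2, but the announced statements do not include Theorem 3.

### Method

We follow the strategy that Gut and Joó [GJ] used for vertex-flames in digraphs of size $\aleph_1$. One cuts the structure along a continuous chain of elementary submodels, solves it layer by layer, and maintains an invariant on the unprocessed remainder. We also use their splicing device [GJ, §3.5], which combines one witness inside a submodel with another outside it. In place of submodels we use sets closed under explicit functions.

The main new step is Theorem 10, which says that the absence of hindrances passes to the remainder. Its proof is a matroid version of the pressing-down and "popular vertex" arguments of [ANS, A, AB]; compare [J3]. We apply it twice. The first application is to the dual problem, tested in a forcing extension where the ground set is countable. This starts an induction on cardinals, and the second application carries the induction through. At singular cardinals we adapt Shelah's compactness argument [S], in the form given by Hodges [H].

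## 2. Preliminaries

### Systems

We use a self-dual formulation in the spirit of [BC]. A *system* $\Sigma$ consists of finitary matroids $A,B$ on disjoint sets $E_A,E_B$, and a partition of $E=E_A\cup E_B$ into two-element sets called *pairs*. Its matroid is
$$L=A\oplus B^*.$$
For $S\subseteq E$ put $S_A=S\cap E_A$, $S_B=S\cap E_B$ and
$$\operatorname{sp}(S)=E_B\cup\operatorname{span}_A(S_A).$$
This is a finitary closure operator on $E$.

A set is *whole* if it is a union of pairs, and *thin* if it contains no pair. A *transversal* of a whole set consists of one element from each of its pairs. A *solution* of $\Sigma$ is an $L$-independent transversal $T$ of $E$. Independence here means that $T_A$ is independent in $A$ and $(E\setminus T)_B$ spans $B$.

For whole $X$ define two systems, with the inherited pairs:

- $\Sigma[X]$ has ground set $X$ and finitary matroids $A|X_A$ and $B|X_B$;
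- $\Sigma/\!/X$ has ground set $E\setminus X$ and finitary matroids $A/X_A$ and $B/X_B$.

The mixed matroids $L^*$ and $L/X$ also define systems. In general $L/X$ is not the matroid of $\Sigma/\!/X$.

We call $(H,D)$ a *frame* if $H$ is whole, $D\subseteq H$ is thin, and every $B$-circuit that meets $H$ meets $D$. The last condition says that $D_B$ spans $H_B$ in $B^*$. Equivalently, $(H\setminus D)_B$ is independent in $B.H_B$.

A frame is a *wave* if $H\subseteq\operatorname{sp}(D)$. Thus a wave is a whole set $H$ with a thin subset $D$ that spans it in $L$. A wave is a *hindrance* if $D$ misses some pair contained in $H$. A system is *unhindered* if it has no hindrance. These notions are adapted from [AZ].

The frames of $\Sigma/\!/X$ are exactly the frames $(H,D)$ of $\Sigma$ with $H\cap X=\varnothing$, because $(B/X_B).H_B=B.H_B$. Such a frame is a wave of $\Sigma/\!/X$ exactly when $H\subseteq\operatorname{sp}(D\cup X)$.

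Our main task is to show that every unhindered system has a solution.

**Lemma 4.** If $(H,D)$ and $(R,S)$ are frames, then so is $(H\cup R,(D\setminus R)\cup S)$. We say that it arises by *overwriting* $(H,D)$ with $(R,S)$.

*Proof.* The second set is thin because $R$ is whole. A $B$-circuit that meets $R$ meets $S$. One that meets $H$ but not $R$ meets $D\setminus R$. ∎

**Lemma 5** (cf. [AZ, J1]). There is a largest set $W$ that carries a wave, and $L/W$ has no nonempty wave.

*Proof.* Well-order the waves as $(H_\alpha,D_\alpha)$. Put $W=\bigcup H_\alpha$ and $D=\bigcup_\alpha(D_\alpha\setminus\bigcup_{\beta<\alpha}H_\beta)$. Then $D$ is thin, and by induction it spans every $H_\alpha$ in $L$. If $(R,S)$ is a wave of $L/W$, then $(W\cup R,D\cup S)$ is a wave of $L$, so $R=\varnothing$. ∎

**Lemma 6.** Let $(X_\alpha)_{\alpha\le\delta}$ be a continuous increasing chain of whole sets with $X_0=\varnothing$. If $T_\alpha$ solves the *layer* $(\Sigma/\!/X_\alpha)[X_{\alpha+1}\setminus X_\alpha]$ for each $\alpha<\delta$, then $T=\bigcup T_\alpha$ solves $\Sigma[X_\delta]$.

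*Proof.* An $A$-circuit in $T$ would contradict independence in the last layer that it meets. By induction on $\alpha$, the set $(X_\alpha\setminus T)_B$ spans $(X_\alpha)_B$ in $B$. ∎

**Lemma 7.** Every countable unhindered system has a solution.

*Proof.* Apply Theorem J to $L$ and the matroid $P$ whose independent sets are the thin sets. We get a thin $L$-independent set $I=I_L\sqcup I_P$ with $E=\operatorname{span}_L(I_L)\cup\operatorname{span}_P(I_P)$. Let $H$ be the union of the pairs missed by $I_P$. Then $(H,I_L)$ is a wave. It is not a hindrance, so $I$ meets every pair. ∎

### Closed sets

Let $\kappa$ be an infinite regular cardinal. A *$\kappa$-function* $f$ assigns to each finite subset of $E$ a subset of $E$ of size less than $\kappa$. A set $X$ is *$f$-closed* if it is whole and $f(F)\subseteq X$ for all finite $F\subseteq X$.

The union of a nonempty chain of $f$-closed sets is $f$-closed. If $\kappa>\omega$, every set of size less than $\kappa$ lies in an $f$-closed set of size less than $\kappa$. If $\kappa=\omega$, every $Z$ lies in an $f$-closed set of size at most $|Z|+\aleph_0$.

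**Lemma 8.** Let $J$ be independent in a finitary matroid $Q$. For finite $F$, let $\varphi_J(F)$ be the set of elements of $J$ that lie in a circuit contained in $F\cup J$. Then $\varphi_J(F)$ is finite. If $\varphi_J(F)\subseteq X$ for all finite $F\subseteq X$, then $J\setminus X$ is independent in $Q/X$.

*Proof.* Extend $J$ to a base of $Q|(F\cup J)$. This base has finitely many fundamental circuits, and an element in none of them is a coloop of $Q|(F\cup J)$. This proves finiteness. The hypothesis on $X$ implies that no circuit in $X\cup J$ meets $J\setminus X$, which is the second assertion. ∎

### Virtual hindrances

Fix an infinite cardinal $\theta$. Until the end of Section 5 all systems have size at most $\theta$. As $\theta$ is arbitrary, this loses nothing.

Let $V$ be the universe and $V[G]$ its extension by the collapse $\operatorname{Col}(\omega,\theta)$, in which $\theta$ is countable. As usual, statements about $V[G]$ abbreviate statements about the forcing relation. We use the following standard consequence of the weak homogeneity of the collapse (see [K]).

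**(Hom)** A subset of a set in $V$ that is definable in $V[G]$ from parameters in $V$ belongs to $V$ and does not depend on $G$.

A finitary matroid of $V$ is read in $V[G]$ as the finitary matroid with the same circuits. This commutes with restriction and contraction by sets in $V$. A system is read in $V[G]$ through $A$ and $B$. Since their circuits are finite, being $L$-independent, a solution, a wave or a hindrance has the same meaning in $V$ and $V[G]$ for objects of $V$.

A system is *virtually unhindered* if it is unhindered in $V[G]$. It is then also unhindered in $V$. All sets belong to $V$ unless we say otherwise.

## 3. The remainder stays unhindered

For a family $\Gamma$ of sets, call $S$ *$\Gamma$-saturated* if $C-e\subseteq S$ implies $e\in S$ whenever $e\in C\in\Gamma$.

Given a whole set $R$ and a family $\mathcal D$ of subsets of $R$, let $\Gamma(R,\mathcal D)$ be the set of $A$-circuits $C\subseteq R$ such that $C\cup D$ is thin for some $D\in\mathcal D$. We call $(R,\mathcal D)$ a *core* if $\mathcal D\ne\varnothing$ and every $D\in\mathcal D$ satisfies:

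- (a) $(R,D)$ is a hindrance;
- (b) every $\Gamma(R,\mathcal D)$-saturated superset of $D$ contains $R_A$.

**Lemma 9.** Every system with a hindrance has a core.

*Proof.* Let $(H,D_0)$ be a hindrance. Shrinking $D_0$, we may assume that it is a base of $L|H$.

Suppose that $D$ is a thin base of $L|H$ and that $z\in H$ lies in a pair missed by $D$. For any $y\ne z$ in the fundamental circuit $C_L(z,D)$, the set $D-y+z$ is again a thin base, and it misses the pair of $y$. Call this a *move*.

Let $\mathcal D_0$ consist of the bases reachable from $D_0$ by finitely many moves. Moves are reversible, so any member of $\mathcal D_0$ is reachable from any other. Let $R$ be the union of the pairs in $H$ that are missed by some member of $\mathcal D_0$. Put $\mathcal D=\{D\cap R:D\in\mathcal D_0\}$.

Call $C_L(z,D)$ *active* if $D\in\mathcal D_0$ and $z\in H$ lies in a pair missed by $D$. Every active circuit lies in $R$, since each of its elements other than $z$ can be removed by a move.

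Fix $D\in\mathcal D_0$, and let $S\supseteq D\cap R$ be saturated for the active circuits. By induction on the number of moves, $S$ contains $D'\cap R$ for every $D'\in\mathcal D_0$. Each $z\in R$ lies in a pair missed by some such $D'$, and the circuit $C_L(z,D')$ then gives $z\in S$. So $R\subseteq S$.

Taking $S=\operatorname{span}_L(D\cap R)$ proves (a), since $D$ misses a pair in $R$. Every active circuit lies within $E_A$ or within $E_B$, and those in $E_A$ belong to $\Gamma(R,\mathcal D)$. So the same induction, restricted to $E_A$, proves (b). ∎

**Theorem 10.**

(i) Let $\Sigma$ be unhindered and let $\kappa$ be regular and uncountable. There is a $\kappa$-function $f$ such that $\Sigma/\!/X$ is unhindered for every $f$-closed $X$ with $|X|<\kappa$.

(ii) Let $\Sigma$ be virtually unhindered. There is an $\omega$-function $f$ such that $\Sigma/\!/X$ is virtually unhindered for every $f$-closed $X$.

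*Proof.* Steps 1–3 treat both cases together. In case (ii) put $\kappa=\omega$.

For whole $X$, let $\Gamma_X$ be the union of the families $\Gamma(R,\mathcal D)$ over all cores of $\Sigma/\!/X$, with two conventions:

- in case (i), put $\Gamma_X=\varnothing$ when $|X|\ge\kappa$;
- in case (ii), take the cores in $V[G]$.

In both cases the map $X\mapsto\Gamma_X$ belongs to $V$, by (Hom), and $\Gamma_X$ consists of circuits of $A/X_A$.

**Step 1: a closure operator.** Call a family of whole sets *large* if it contains all $f$-closed sets for some $\kappa$-function $f$. Call it *stationary* if it meets every large family. Finite intersections of large families are large. If $|Z|<\kappa$, the whole sets containing $Z$ form a large family.

The usual pressing-down principle holds: if $F_X\subseteq X$ is finite for each $X$ in a stationary family, then $F_X$ is constant on a stationary subfamily. Otherwise, for each finite $F$ choose $f_F$ such that no $f_F$-closed member $X$ has $F_X=F$. The family has a member $X$ that is closed under
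$$K\longmapsto\bigcup_{F,F'\subseteq K}f_F(F').$$
This $X$ is $f_{F_X}$-closed, a contradiction.

For a large family $\mathcal A$, an *$\mathcal A$-sequence* is a finite, possibly empty, sequence $(X_1,C_1),\dots,(X_n,C_n)$ such that
$$X_i\in\mathcal A,\qquad C_i\in\Gamma_{X_i},\qquad C_i\subseteq X_j\ \text{ for } i<j.$$
For finite $T\subseteq E$, put $e\in\operatorname{cl}(T)$ if for every large $\mathcal A$ there is an $\mathcal A$-sequence with
$$e\in\operatorname{sp}(T\cup C_1\cup\dots\cup C_n).$$
For arbitrary $S\subseteq E$, in $V$ or in $V[G]$, let $\operatorname{cl}(S)$ be the union of the sets $\operatorname{cl}(T)$ over finite $T\subseteq S$.

The operator $\operatorname{cl}$ is monotone, and $\operatorname{sp}(S)\subseteq\operatorname{cl}(S)$. It is also idempotent. Indeed, finitely many witnessing sequences can be chosen one after another, each inside the large family of those $X\in\mathcal A$ that contain all circuits used so far. Their concatenation is an $\mathcal A$-sequence.

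**Step 2: the family**
$$\mathcal A_0=\{X\text{ whole}:\ e\in\operatorname{cl}(C-e)\text{ whenever }e\in C\in\Gamma_X\}$$
**is large.**

Suppose not, so that its complement is stationary. For each whole $X\notin\mathcal A_0$ choose $e_X\in C_X\in\Gamma_X$ and a large family $\mathcal A_X$ witnessing $e_X\notin\operatorname{cl}(C_X-e_X)$. Choose also a finite $F_X\subseteq X_A$ such that $C_X$ is dependent in $A/F_X$. Then $C_X$ is a circuit of $A/F_X$. On a stationary family $\mathcal S$ the set $F_X$ has a constant value $F$.

Put $n=|F|+1$. Choose $X_1,\dots,X_n\in\mathcal S$ successively so that, writing $C_i=C_{X_i}$ and $e_i=e_{X_i}$,
$$X_j\in\mathcal A_{X_i}\quad\text{and}\quad C_i\subseteq X_j\qquad(i<j).$$
The sets $C_i$ are pairwise disjoint, because $C_j\cap X_j=\varnothing$. Each $C_j-e_j$ is independent in $A/(X_j)_A$, hence in $A/(F\cup C_1\cup\dots\cup C_{j-1})$. So $T=\bigcup_i(C_i-e_i)$ is independent in $A/F$.

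Put $U=\bigcup_iC_i$. The matroid $(A/F)|U$ has the base $T$, whose fundamental circuits are the disjoint sets $C_i$. It is therefore the direct sum of these circuits.

The set $U$ has $|T|+n$ elements. It is spanned in $A$ by $T\cup F$, which has $|T|+n-1$ elements. So $U$ contains an $A$-circuit $K$. In $A/F$, each element of $K$ is spanned by the others. Hence $K$ is a union of some of the $C_i$.

For the least $i$ with $C_i\subseteq K$ we obtain
$$e_i\in\operatorname{sp}\bigl((C_i-e_i)\cup C_{i+1}\cup\dots\cup C_n\bigr).$$
But $(X_j,C_j)_{j>i}$ is an $\mathcal A_{X_i}$-sequence. This contradicts the choice of $\mathcal A_{X_i}$.

**Step 3: good frames.** From now on, frames in case (ii) are taken in $V[G]$. Call a frame $(R,S)$ *good* if

- $R\subseteq\operatorname{cl}(S)$, and
- in case (i), $R\subseteq\operatorname{sp}(S\cup Y_R)$ for some $Y_R\subseteq R$ with $|Y_R|<\kappa$.

Overwriting a good frame $(H,D)$ with a good frame $(R,S)$ gives a good frame. This follows from $D\subseteq(D\setminus R)\cup R$, using $Y_H\cup Y_R$ for the second condition.

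Let $X\in\mathcal A_0$, with $|X|<\kappa$ in case (i). If $(R,\mathcal D)$ is a core of $\Sigma/\!/X$ and $D\in\mathcal D$, then $(R,D)$ is good. Indeed, $\operatorname{cl}(D)$ is $\Gamma_X$-saturated and contains $E_B$, so it contains $R$ by (b). In case (i), let $Y_R$ be a base of $(R\setminus D)_A$ in $A/D_A$. It is spanned there by $X_A$, so $|Y_R|\le|X|$.

Consequently, for $X\in\mathcal A_0$, every $C\in\Gamma_X$ is contained in $S$ for some good frame $(R,S)$ with $R\cap X=\varnothing$. Take $S=D\cup C$, with $D$ as in the definition of $\Gamma(R,\mathcal D)$. We deduce:

> $(*)$ If $T$ is finite, $e\in\operatorname{cl}(T)$ and $|Z|<\kappa$, then there is a good frame $(R,S)$ with $R\cap Z=\varnothing$ and $e\in\operatorname{sp}(T\cup S)$.

To see this, take a witnessing sequence $(X_i,C_i)$ with $Z\subseteq X_i\in\mathcal A_0$. Choose good frames $(R_i,S_i)$ with $C_i\subseteq S_i$ and $R_i\cap X_i=\varnothing$. Starting from the empty frame, overwrite with these in order. Each $C_i$ survives, because $C_i\subseteq X_j$ for $j>i$. This proves $(*)$.

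Now suppose that the theorem fails. Since $\mathcal A_0$ is large, there is $X\in\mathcal A_0$ such that $\Sigma/\!/X$ has a hindrance. Here $|X|<\kappa$ in case (i), and the hindrance lies in $V[G]$ in case (ii). By Lemma 9 there are a good frame $(H_0,D_0)$ and a pair $s\subseteq H_0$ missed by $D_0$. We turn this frame into a hindrance of $\Sigma$, which is a contradiction.

**Step 4: case (ii).** Work in $V[G]$, where $E$ is countable. We construct good frames $(H_n,D_n)$ and finite whole sets $Y_n\subseteq H_n$, starting with $Y_0=s$. The sets $H_n$ and $Y_n$ will increase, and $D_{n+1}\cap Y_n=D_n\cap Y_n$.

At step $n$ we treat an element $e\in H_n$. Choose a finite $T\subseteq D_n$ with $e\in\operatorname{cl}(T)$. Apply $(*)$ with $Z=Y_n\cup T$, and overwrite $(H_n,D_n)$ with the resulting frame to get $(H_{n+1},D_{n+1})$. Then $e\in\operatorname{sp}(D_{n+1})$. Choose $Y_{n+1}\supseteq Y_n+e$ so that $e\in\operatorname{sp}(D_{n+1}\cap Y_{n+1})$.

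Since $E$ is countable, we can arrange to treat every element of $H=\bigcup H_n$. Put $D=\bigcup(D_n\cap Y_n)$. Then $D$ is thin, $D$ misses $s$, and $H\subseteq\operatorname{sp}(D)$. If a $B$-circuit $C$ meets $H$, then $C\cap H\subseteq Y_n$ for some $n$, so $C$ meets $D_n\cap Y_n$. Thus $(H,D)$ is a hindrance in $V[G]$.

**Step 5: case (i).** A *state* is a triple $(H,D,Y)$ in which $(H,D)$ is a frame, $Y\subseteq H$ is whole, $|Y|<\kappa$, and
$$H\subseteq\operatorname{sp}(D\cup Y),\qquad Y\subseteq\operatorname{cl}(D\cap Y).\tag{1}$$
The frame of a state is good. A state $(H',D',Y')$ *extends* $(H,D,Y)$ if
$$H\subseteq H',\qquad Y\subseteq Y',\qquad D\mathbin{\triangle}(D'\cap H)\subseteq Y'\setminus Y.$$
This relation is transitive, and an extension never changes $D$ on $Y$.

There is a state $(H_0,D_0,Y_0)$ with $s\subseteq Y_0$. To obtain it, close $s\cup Y_{H_0}$ under completing pairs and under adding, for each element $y$, a finite subset of $D_0$ whose $\operatorname{cl}$-closure contains $y$.

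*Limits.* Let $(H_\alpha,D_\alpha,Y_\alpha)$ be an increasing sequence of states, of limit length less than $\kappa$. Put $H=\bigcup H_\alpha$ and $Y=\bigcup Y_\alpha$. After an element enters some $H_\alpha$, its membership in the sets $D_\beta$ changes at most once. Let $D$ be their pointwise limit.

Since pairs and $B$-circuits are finite, $(H,D)$ is a frame. For each $\alpha$ we have $D_\alpha\mathbin{\triangle}(D\cap H_\alpha)\subseteq Y\setminus Y_\alpha$. In particular $D_\alpha\subseteq D\cup Y$ and $D_\alpha\cap Y_\alpha\subseteq D\cap Y$, which gives (1). By regularity $|Y|<\kappa$. So $(H,D,Y)$ is a state extending the whole sequence.

*Splicing.* We claim that, for any state $(H,D,Y)$ and any $e\in Y$, there is an extension $(H',D',Y')$ with $e\in\operatorname{sp}(D'\cap Y')$.

Choose a finite $T\subseteq D\cap Y$ with $e\in\operatorname{cl}(T)$. Take $(R,S)$ from $(*)$ with $Z=Y$, and put
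$$H'=H\cup R,\qquad D^1=(D\setminus R)\cup S,\qquad D^2=D\cup(S\setminus H).$$
By Lemma 4, both $(H',D^1)$ and $(H',D^2)$ are frames. Moreover,
$$H'\subseteq\operatorname{cl}(D^1),\qquad e\in\operatorname{sp}(D^1),\qquad H'\subseteq\operatorname{sp}(D^2\cup Y\cup Y_R).$$
The set $J=(H'\setminus D^2)_B$ is independent in the finitary matroid $Q=B.H'_B$. By closing off, choose a whole $Y'\subseteq H'$ of size less than $\kappa$ such that

- $Y\cup Y_R\subseteq Y'$ and $e\in\operatorname{sp}(D^1\cap Y')$;
- $Y'\subseteq\operatorname{cl}(D^1\cap Y')$;
- $\varphi_J(F)\subseteq Y'$ for all finite $F\subseteq Y'_B$, with $\varphi_J$ computed in $Q$.

Define
$$D'=(D^1\cap Y')\cup(D^2\setminus Y').$$
This set is thin because $Y'$ is whole. The set $(H'\setminus D')_B$ is the union of $(Y'\setminus D^1)_B$ and $J\setminus Y'$. The first is independent in $Q$, and the second is independent in $Q/Y'_B$ by Lemma 8. So $(H',D')$ is a frame.

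Condition (1) holds because $D'\cup Y'=D^2\cup Y'$ and $D'\cap Y'=D^1\cap Y'$. Finally, $D^1$ agrees with $D$ on $Y$, and $D^2$ agrees with $D$ on $H$. So $(H',D',Y')$ is the required extension.

*Conclusion.* Treat all elements of $Y$ in turn, taking limits where needed. This shows that every state $(H,D,Y)$ has an extension with $Y\subseteq\operatorname{sp}(D'\cap Y')$. Repeat this $\omega$ times, starting from $(H_0,D_0,Y_0)$, and take the limit $(H,D,Y)$. Then $Y\subseteq\operatorname{sp}(D)$, so $H\subseteq\operatorname{sp}(D)$ by (1). Since $D$ still misses $s$, the frame $(H,D)$ is a hindrance. ∎

## 4. Solutions in the collapse

**Lemma 11.** If $\Sigma$ is virtually unhindered, there is an $\omega$-function $g$ such that $\Sigma[X]$ is virtually unhindered for every $g$-closed $X$.

*Proof.* A *position* is a triple $(s,K,Z)$ of pairwise disjoint finite subsets of $E$, where $s$ is a pair, $K$ is thin and $Z$ is whole. An *extension* is a position $(s,K',Z')$ with $K\subseteq K'$ and $Z\subseteq Z'$.

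A *task* is an element $e\in E_A$ or a $B$-circuit $C$. The position *settles* $e$ if $e\in Z\cup\operatorname{sp}(K)$. It settles $C$ if $C\subseteq Z$ or $C\cap K\ne\varnothing$. A settled task stays settled in every extension.

Let $\mathcal P_0$ be the set of all positions. Let $\mathcal P_{\alpha+1}$ consist of those $p\in\mathcal P_\alpha$ such that each task is settled by some extension of $p$ in $\mathcal P_\alpha$. Take intersections at limits. The sequence eventually becomes constant.

Its final value is empty. Otherwise, in $V[G]$ we could enumerate the tasks and settle them all along a sequence of extensions $(s,K_n,Z_n)$. Then $(E\setminus\bigcup Z_n,\bigcup K_n)$ would be a hindrance.

So every position $p$ has a rank $\rho$, defined by $p\in\mathcal P_\rho\setminus\mathcal P_{\rho+1}$. It also has a task $\tau(p)$ such that all extensions of $p$ settling $\tau(p)$ have smaller rank. Let $g(F)$ consist of the elements involved in the tasks $\tau(p)$, for the finitely many positions $p$ whose three sets lie in $F$.

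Let $X$ be $g$-closed. Suppose that in $V[G]$ the system $\Sigma[X]$ has a hindrance $(H,D)$, with $D$ missing the pair $s\subseteq H$. Among the positions $(s,K,Z)$ with $K\subseteq D$ and $Z\subseteq X\setminus H$, choose $p$ of least rank.

The task $\tau(p)$ lies in $X$. If it avoids $H$, settle it by adding finitely many pairs of $X\setminus H$ to $Z$. Otherwise settle it by adding finitely many elements of $D$ to $K$. Either way we contradict the choice of $p$. ∎

**Proposition 12.** Every virtually unhindered system has a solution in $V$.

*Proof.* We use induction on $\lambda=|E|$. For countable $E$ apply Lemma 7. Otherwise enumerate $E$ as $(e_\alpha)_{\alpha<\lambda}$ and take $f$ from Theorem 10(ii).

We build a continuous chain $(X_\alpha)_{\alpha\le\lambda}$ with $X_0=\varnothing$, all later terms $f$-closed, and $|X_\alpha|\le|\alpha|+\aleph_0$. Given $X_\alpha$, the system $\Sigma/\!/X_\alpha$ is virtually unhindered. Let $g_\alpha$ be its function from Lemma 11. Let $X_{\alpha+1}$ be the closure of $X_\alpha+e_\alpha$ under $f$ and $F\mapsto g_\alpha(F\setminus X_\alpha)$.

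Every layer is virtually unhindered and has size less than $\lambda$. So it has a solution by induction. Apply Lemma 6. ∎

**Proposition 13.** Every system that is unhindered in $V$ has a solution in $V[G]$.

*Proof.* In $V[G]$, let $U$ be the largest set carrying a wave of the dual $L^*$. By (Hom), $U\in V$. Put $W=E\setminus U$.

By Lemma 5, applied in $V[G]$, the system $L^*/U=(L|W)^*$ is virtually unhindered. By Proposition 12 it has a solution in $V$. The complement $T$ of this solution in $W$ is a transversal of $W$ that spans $W$ in $L$. If $T$ contained an $L$-circuit, deleting one element of that circuit would give a hindrance in $V$. So $T$ is $L$-independent.

In $V[G]$, extend the thin set of a wave of $L^*$ on $U$ to a transversal $S$ of $U$. Since $S$ spans $L^*|U$, the transversal $U\setminus S$ is independent in $(L^*|U)^*=L/W$. Hence $T\cup(U\setminus S)$ is a solution. ∎

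## 5. The induction on cardinals

Call $(X,T)$ a *stage* of $\Sigma$ if $X$ is whole, $T$ solves $\Sigma[X]$, and $\Sigma/\!/X$ is unhindered.

**Theorem 14.** Let $\mu$ be an infinite cardinal. For every unhindered system $\Sigma$ and every $Z\subseteq E$ with $|Z|\le\mu$, there is a stage $(X,T)$ with $Z\subseteq X$ and $|X|\le\mu$. In particular, every unhindered system has a solution.

*Proof.* We use induction on $\mu$, for all systems simultaneously. By Theorem 10(i), fix a $\mu^+$-function $g$ such that $\Sigma/\!/X$ is unhindered for all $g$-closed $X$ of size at most $\mu$. It suffices to find such an $X\supseteq Z$ for which $\Sigma[X]$ has a solution.

**The case $\mu=\aleph_0$.** Let $\mathcal K$ be the family of finite sets that are contained in some solution in $V[G]$. By (Hom), $\mathcal K\in V$. By Proposition 13, $\varnothing\in\mathcal K$.

For $K\in\mathcal K$ and $e\in E$, choose $K^e\in\mathcal K$ containing $K$ such that

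- $K^e$ meets the pair of $e$;
- if $e\in E_B$, then $e$ is spanned in $B$ by those partners of elements of $K^e$ that lie in $E_B$.

A sufficiently large finite part of any solution containing $K$ has these properties. Since $\mathcal K\in V$, the choices can be made in $V$.

Take a countable $g$-closed $X\supseteq Z$ such that $K^e\subseteq X$ whenever $K\in\mathcal K$ and $K+e\subseteq X$. Run through the elements $e_n$ of $X$, putting $K_0=\varnothing$ and $K_{n+1}=K_n^{e_n}$. Then $\bigcup K_n$ solves $\Sigma[X]$.

For uncountable $\mu$, apply the induction hypothesis to $\Sigma/\!/X$ and use Lemma 6. This gives:

> $(**)$ Let $\aleph_0\le\nu<\mu$. If $(X,T)$ is a stage and $|X|,|Z'|\le\nu$, then there is a stage $(X',T')$ with $X\cup Z'\subseteq X'$, $T\subseteq T'$ and $|X'|\le\nu$.

**The case of regular uncountable $\mu$.** Take a $\mu$-function $f$ from Theorem 10(i). Fix enumerations, of length at most $\mu$, of $Z$ and of every set $g(F)$.

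We build a continuous increasing sequence of stages $(X_\alpha,T_\alpha)_{\alpha<\mu}$ with $|X_\alpha|<\mu$, starting from the empty stage. At a successor step use $(**)$ to make $X_{\alpha+1}$ contain

- $f(F)$, for every finite $F\subseteq X_\alpha$;
- the elements of $g(F)$ with index below $\alpha$, for every finite $F\subseteq X_\alpha$;
- the elements of $Z$ with index below $\alpha$.

By regularity, these are fewer than $\mu$ elements.

At a limit $\alpha<\mu$ take unions. Then $T_\alpha$ solves $\Sigma[X_\alpha]$. The set $X_\alpha$ is $f$-closed and has size less than $\mu$, so we again have a stage.

Finally, $X=\bigcup X_\alpha$ is $g$-closed, contains $Z$ and has size at most $\mu$. The set $\bigcup T_\alpha$ solves $\Sigma[X]$.

**The case of singular $\mu$.** Put $\lambda=\operatorname{cf}\mu$. Choose a continuous increasing sequence $(\mu_i)_{i<\lambda}$ of cardinals below $\mu$, with supremum $\mu$ and $\mu_0\ge\lambda$.

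For $i<\lambda$ and $n<\omega$ we construct stages $(X_i^n,T_i^n)$ with $|X_i^n|\le\mu_i$. They increase with $n$ and are empty for $n=0$. Given all stages with upper index $n$, choose

- a $g$-closed set $Y^n\supseteq Z\cup\bigcup_iX_i^n$ of size at most $\mu$, written as $Y^n=\bigcup_iY_i^n$ with $|Y_i^n|\le\mu_i$;
- injections $h_j^n:X_j^n\to\mu_j$ for $j<\lambda$.

Use $(**)$ to extend $(X_i^n,T_i^n)$ so that $X_i^{n+1}$ contains

1. the set $Y_i^n$;
2. the set $\{x\in X_j^n:h_j^n(x)<\mu_i\}$, for every $j<\lambda$;
3. the set $\varphi_J(F)$, computed in $A$ with $J=(T_{i+1}^n)_A$, for every finite $F\subseteq(X_i^n)_A$.

These requirements involve at most $\mu_i$ elements.

Put $X_i=\bigcup_nX_i^n$ and $T_i=\bigcup_nT_i^n$, so that $T_i$ solves $\Sigma[X_i]$. By requirement 1, the set $X=\bigcup_iX_i$ is the increasing union of the sets $Y^n$. So it is $g$-closed, contains $Z$ and has size at most $\mu$.

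By requirement 2, the sets $X_i$ increase with $i$. The chain is also continuous. Indeed, if $j$ is a limit and $x\in X_j^n$, then $h_j^n(x)<\mu_i$ for some $i<j$, and so $x\in X_i$.

An $A$-circuit contained in $X_i\cup T_{i+1}$ lies in $X_i^n\cup T_{i+1}^n$ for some $n$. By requirement 3 it lies in $X_i$. Hence $(T_{i+1}\setminus X_i)_A$ is independent in $A/(X_i)_A$. Also $(X_{i+1}\setminus T_{i+1})_B$ spans $(X_{i+1})_B$ in $B$, so its part outside $X_i$ spans $(X_{i+1}\setminus X_i)_B$ in $B/(X_i)_B$.

Thus $T_{i+1}\setminus X_i$ solves the layer between $X_i$ and $X_{i+1}$. Apply Lemma 6 to these solutions, with $T_0$ on the initial layer $X_0$. This gives a solution of $\Sigma[X]$. ∎

## 6. Intersection and packing/covering

*Proof of Theorem 1.* Form the mixed matroid $L=M\oplus N^*$ on two copies of $\Omega$, and pair the two copies of each element.

Let $W$ be the largest set carrying a wave. Extend the thin set of such a wave to a transversal of $W$. By Lemma 5 and Theorem 14, the system $L/W$ has a solution. Together these form a transversal $T$ such that $T\cap W$ spans $W$ in $L$ and $T\setminus W$ is independent in $L/W$.

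Let $\Omega_M\subseteq\Omega$ correspond to $W$, and put $\Omega_N=\Omega\setminus\Omega_M$. Let $J$ be the set of elements whose $M$-copy lies in $T$. Reading the two properties of $T$ in $M$ and in $N^*$, we obtain:

- $J\cap\Omega_M$ spans $M|\Omega_M$ and is independent in $(N^*|\Omega_M)^*=N/\Omega_N$;
- $J\cap\Omega_N$ is independent in $M/\Omega_M$ and spans $(N^*/\Omega_M)^*=N|\Omega_N$.

Choose a base $I_M\subseteq J$ of $M|\Omega_M$ and a base $I_N\subseteq J$ of $N|\Omega_N$. Then $I_M\cup I_N$ is independent in both matroids and witnesses the intersection property. ∎

*Proof of Theorem 2.* We use the reduction of [BC]. On $\Omega\times\Theta$ let $M=\bigoplus_iM_i$. Let $N$ be the partition matroid that allows one element from each set $\{e\}\times\Theta$. Both are mixed. By Theorem 1 there is a common independent set $I_M\sqcup I_N$ with
$$\operatorname{span}_M(I_M)\cup\operatorname{span}_N(I_N)=\Omega\times\Theta.$$
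Let $\Omega_c$ be the projection of $I_N$ to $\Omega$, and put $\Omega_p=\Omega\setminus\Omega_c$.

The set $I_M$ lies in $\Omega_p\times\Theta$ and spans it in $M$. So the sets $\{e:(e,i)\in I_M\}$ are pairwise disjoint spanning sets of the matroids $M_i|\Omega_p$. The set $I_N$ is independent in $M/(\Omega_p\times\Theta)$. So the sets $\{e:(e,i)\in I_N\}$ are independent in the matroids $M_i.\Omega_c$, and they cover $\Omega_c$. ∎

## 7. Weighted intersection

In this section $M$ and $N$ are finitary. We first need the finitary version of the Kundu–Lawler theorem [KL] (see also [J4]), and include a proof.

**Lemma 15.** For common independent sets $I_0,I_1$ there is a common independent set that spans $I_0$ in $M$ and $I_1$ in $N$.

*Proof.* Well-order $I_0\cup I_1$ with $I_0$ as an initial segment. For $I_0\cap I_1\subseteq Y\subseteq I_0$, let $K(Y)$ consist of the elements of $Y\cup I_1$ that are not $N$-spanned by their predecessors in $Y\cup I_1$. Then $K(Y)$ is an $N$-base of $Y\cup I_1$ with $K(Y)\cap I_0=Y$. The set $K(Y)\setminus I_0$ decreases as $Y$ increases.

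Consider the sets $Y$ for which $K(Y)$ is $M$-independent. They include $I_0\cap I_1$. They are closed under unions of chains, because $M$ is finitary. Take a maximal one. If some $e\in I_0$ were not $M$-spanned by $K(Y)$, then $K(Y+e)\subseteq K(Y)+e$ would be $M$-independent, a contradiction. So $K(Y)$ is as required. ∎

**Lemma 16.** For every common independent set $I$, the intersection property is witnessed by a set $I'$ that spans $I$ in both matroids.

*Proof.* Take a witness $J$ and a partition $\Omega_M\sqcup\Omega_N$ from Theorem 1. Let $I_1$ be a base of $I\cap\Omega_M$ in $N/\Omega_N$. Both $J\cap\Omega_M$ and $I_1$ are common independent sets of $M|\Omega_M$ and $N/\Omega_N$.

By Lemma 15 there is a base $I'_M$ of $M|\Omega_M$ that is independent in $N/\Omega_N$ and spans $I\cap\Omega_M$ there. Define $I'_N$ symmetrically. Then $I'=I'_M\cup I'_N$ is as required. ∎

*Proof of Theorem 3.* We solve one unweighted problem for each weight level, as is done for finite matroids in [HKK].

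Allow negative integer weights. If $w\le0$, then $I=\varnothing$ and $u=v=0$ satisfy conditions 1 and 2. Since $w$ is bounded, it suffices to pass from a triple $(I,u,v)$ for $w$ to a triple for $w+1$.

Define the finitary matroid
$$M_u=\bigoplus_{t\ge0}\,(M|\{u\ge t\})/\{u>t\},$$
and define $N_v$ likewise. By condition 2, the set $I$ is independent in both and spans each of their summands with $t\ge1$.

Put $Z=\{u+v=w\}$, so that $I\subseteq Z$. Apply Lemma 16 to $M_u|Z$, $N_v|Z$ and $I$. This gives a set $I'$ and a partition $Z=Z_M\sqcup Z_N$. Put
$$F_M=\operatorname{span}_{M_u}(I'\cap Z_M),\qquad F_N=\operatorname{span}_{N_v}(I'\cap Z_N),$$
$$u'=u+\mathbf 1_{F_M},\qquad v'=v+\mathbf 1_{F_N}.$$

The set $I'$ is independent in $M_u$ and $N_v$, hence in $M$ and $N$. Since $Z\subseteq F_M\cup F_N$, we have $u'+v'\ge w+1$. By independence, each element of $I'$ lies in exactly one of $F_M$ and $F_N$. So equality holds on $I'$.

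Since $I'$ spans $I$ in $M_u$, it spans every summand with $t\ge1$. By downward induction on $t$, the set $I'\cap\{u\ge t\}$ spans $\{u\ge t\}$ in $M$ for $t\ge1$. Now
$$\{u'\ge t\}=\{u\ge t\}\cup\bigl(F_M\cap\{u=t-1\}\bigr).$$
The second part is spanned in $M/\{u\ge t\}$ by its subset $I'\cap Z_M\cap\{u=t-1\}$. This proves condition 2 for $u'$, and the proof for $v'$ is the same.

For the final assertion, let $J$ be a common independent set. For $t\ge1$, the set $I\cap\{u\ge t\}$ is a base of $M|\{u\ge t\}$, so
$$|(J\setminus I)\cap\{u\ge t\}|\le|(I\setminus J)\cap\{u\ge t\}|.$$
The same holds for $v$. Summing over $t$ gives
$$w(J\setminus I)\le(u+v)(J\setminus I)\le(u+v)(I\setminus J)=w(I\setminus J).\qquad∎$$

Boundedness cannot be dropped: the conclusion fails when $M=N$ is a uniform matroid of rank one and $w$ is unbounded.
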